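# The arithmetic volume of the moduli space of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the arithmetic volume of the moduli stack $\mathcal A_g$ over $\mathbb Z$ for every $g$, with no undetermined contribution at any prime. More generally, we compute all arithmetic Chern numbers of the Hodge bundle. This is the arithmetic Hirzebruch–Mumford proportionality theorem asked for by Köhler. It follows from the Maillot–Rössler conjecture for the Riemann zeta function and principally polarized semi-abelian schemes, which we prove numerically over $\mathbb Z$ and as an identity of classes over $\mathbb Q$. The new tool is a convergence theorem for Hecke operators on the cohomology of a toroidal compactification.

## 1. Introduction

### Previous results

Let $\bar E$ be the metrized Hodge bundle of a polarized abelian scheme. The Todd form of $\bar E\oplus\bar E^\vee$ is trivial, a fact used by Maillot and Rössler in their work on canonical Green currents [MR2]. The *arithmetic* Todd class is not trivial. For abelian schemes it is given by logarithmic derivatives of $\zeta$ at negative integers [Kö, MR1, MR3].

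Maillot and Rössler conjectured that such formulas persist for semi-abelian schemes, where the metric degenerates [MR1, Conj. 2.1]. Köhler asked for the corresponding proportionality principle on compactified moduli spaces [Kö, §1]. Burgos Gil, Kramer and Kühn built the intersection theory needed to formulate these questions [BKK].

The basic case is the arithmetic volume of $\mathcal A_g$. It was conjectured to be a rational combination of $1$ and the numbers $\zeta'(1-2k)/\zeta(1-2k)$; see [JP, §1.1]. The following was known.

* For $g=1$ it was computed by Bost and by Kühn [Kü].
* For $g=2$ it was computed up to $c_2\log2+c_3\log3$, with $c_2,c_3\in\mathbb Q$, by Jung and von Pippich [JP]. Hörmann's theorem on orthogonal Shimura varieties [Hö] also covers this case, up to bad primes.
* Related formulas hold for Hilbert modular surfaces [BBK] and unitary ball quotients [BH, Guo]. Feng, Yun and Zhang proved a general analogue over function fields [FYZ].

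The number field computations use special divisors, and $\mathcal A_g$ has none when $g\ge3$.

### New results

For a semi-abelian scheme $G\to Y$, let $E=e^*\Omega_{G/Y}$, where $e$ is the zero section. At a principally polarized fibre $\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$, give the forms $2\pi i\,dz_j$ the Gram matrix $4\pi\operatorname{Im}\tau$. This defines $\bar E$ and induces the Petersson metric of [Kü, JP] on $\det E$. Put $\hat\lambda_i=\hat c_i(\bar E)$ and

$$d=\frac{g(g+1)}2,\qquad \gamma_g=\prod_{k=1}^g\frac{|\zeta(1-2k)|}{2},\qquad \kappa_k=\frac{\zeta'(1-2k)}{\zeta(1-2k)}+\frac12\mathcal H_{2k-1},$$

where $\mathcal H_n=1+\frac12+\dots+\frac1n$.

Let $s_j=x_1^j+\dots+x_g^j$ for $j\in\mathbb Z$. For a symmetric Laurent polynomial $F$, let $\langle F\rangle$ be the coefficient of $x_1x_2^3\cdots x_g^{2g-1}$ in $F\prod_{i<j}(x_j-x_i)$.

**Theorem 1.** *For every $g\ge1$, the following equality holds in $\mathbb R$:*

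$$\widehat{\operatorname{vol}}(\overline{\mathcal A}_g):=\widehat{\deg}_{\overline{\mathcal A}_g}\hat\lambda_1^{\,d+1}=-\gamma_g\sum_{k=1}^g\big\langle s_1^{d+1}s_{2k-1}s_{-2k}\big\rangle\,\kappa_k .$$

The coefficients are integers. The first ones are:

| $g$ | $1/\gamma_g$ | coefficients of $\kappa_1,\dots,\kappa_g$ |
|---|---|---|
| 1 | 24 | 1 |
| 2 | 5760 | 4, 4 |
| 3 | 2903040 | 64, 40, 64 |
| 4 | 1393459200 | 5632, 2432, 3584, 5248 |

For example,

$$\widehat{\operatorname{vol}}(\overline{\mathcal A}_3)=-\frac1{362880}\left(8\frac{\zeta'(-1)}{\zeta(-1)}+5\frac{\zeta'(-3)}{\zeta(-3)}+8\frac{\zeta'(-5)}{\zeta(-5)}+\frac{1063}{60}\right).$$

Our degrees are taken on the stack. Those of [Kü, JP] are normalized on the coarse space and are twice as large. Theorem 1 recovers both formulas and shows that $c_2=c_3=0$.

Theorem 1 is the case $P=s_1^{d+1}$ of the next result.

**Theorem 2 (arithmetic proportionality).** *Let $P\in\mathbb Q[x_1,\dots,x_g]$ be symmetric and homogeneous of degree $d+1$. Then*

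$$\widehat{\deg}_{\overline{\mathcal A}_g}\hat P(\bar E)=-\gamma_g\sum_{k=1}^g\langle P\,s_{2k-1}s_{-2k}\rangle\,\kappa_k .$$

Both theorems follow from a statement about arbitrary degenerating families. Let $R$ be $\mathbb Z$ or a localization $\mathbb Z_{(\ell)}$. A *family* over $R$ consists of:

* a regular integral scheme $Y$, flat and projective over $R$;
* a semi-abelian scheme $G\to Y$ whose generic fibre is a principally polarized abelian variety;
* a normal crossings divisor in $Y_{\mathbb Q}$, outside which $G$ is abelian and along which $\bar E$ is log-singular in the sense of [BKK].

Regularity and the last condition can always be achieved by an alteration (§2).

**Theorem 3.** *Let $(Y,G)$ be a family over $\mathbb Z$ and let $k\ge1$. Put*

$$\delta_k=\widehat{\operatorname{ch}}_{2k}(\bar E)+a\big(\kappa_k\operatorname{ch}_{2k-1}(E)\big)\in\widehat{\mathrm{CH}}{}^{2k}(Y).$$

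*(a) For every $x\in\widehat{\mathrm{CH}}{}^{\dim Y-2k}(Y)$, we have $\widehat{\deg}(\delta_k\cdot x)=0$ in $\mathbb R$.*

*(b) The image of $\delta_k$ in $\widehat{\mathrm{CH}}{}^{2k}(Y_{\mathbb Q})$ is zero.*

Thus $\delta_k$ is a numerically trivial vertical class. We do not claim that this vertical class is rationally trivial, and we do not treat nontrivial Artin characters. The formulas in [Kö, MR1] carry an additional multiple of $\log2$, which is invisible once $2$ is inverted. Part (a) shows that no such term occurs over $\mathbb Z$.

### Method

In [MR2] the canonical current is determined by observing that an error term is fixed by $[n]_*$, while $[n]_*$ has no nonzero fixed vector in the space of possible errors. We follow this pattern, with a Hecke operator in place of $[n]_*$.

After multiplying by a constant abelian variety, we may assume that $g$ is large compared with $k$. In that range we show that Hecke operators on a toroidal compactification converge to the projection onto tautological classes. A polynomial in one Hecke operator then moves any cycle, homologically, away from the boundary. There the arithmetic Lefschetz formula applies. No analysis of degenerating analytic torsion is needed.

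Several ideas have antecedents. Hecke invariance of Chern classes was used on compact Shimura varieties by Esnault and Harris [EH]. Equidistribution of cycles as currents on the open variety is studied in [TT], and tautological projections in [CMOP]. Working at one prime at a time is as in [Hö]. The coefficients in Theorem 2 play the role of the eigenweights of [FYZ], and related combinatorics appears in [Kö].

## 2. Conventions and quoted results

All Chow groups have rational coefficients. Put

$$\Lambda=\sum_p\mathbb Q\log p,\qquad \Lambda_\ell=\sum_{p\ne\ell}\mathbb Q\log p .$$

The numbers $\log p$ are linearly independent over $\mathbb Q$, so $\bigcap_\ell\Lambda_\ell=0$.

### Arithmetic Chow rings

We write $\widehat{\mathrm{CH}}{}^*(Y)$ for the arithmetic Chow ring with log-log forms of [BKK], in the normalization of Gillet–Soulé. A class $x$ has an underlying cycle class $\operatorname{cyc}(x)$ and a curvature form $\omega(x)$. Let $H^{m,m}(Y_{\mathbb R})$ be the space of real $(m,m)$-classes on $Y(\mathbb C)$ on which conjugation acts by $(-1)^m$. We use the following facts from [BKK].

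**(A1)** These rings admit pull-backs by morphisms respecting the boundary divisors. Log-singular bundles have functorial arithmetic characteristic classes with the usual formal properties. One has $a(\eta)x=a(\eta\wedge\omega(x))$. The arithmetic degree satisfies $\widehat{\deg}\,a(\eta)=\frac12\int_{Y(\mathbb C)}\eta$ and is multiplied by $e$ under an alteration of degree $e$. It takes values in $\mathbb R$ over $\mathbb Z$, and in $\mathbb R/\Lambda_\ell$ over $\mathbb Z_{(\ell)}$.

**(A2)** Log-log forms are integrable and have no residues. The form $\omega(x)$ represents the cohomology class of $\operatorname{cyc}(x)$ on $Y(\mathbb C)$.

**(A3)** If $x\in\widehat{\mathrm{CH}}{}^{m+1}(Y)$ has $\operatorname{cyc}(x)=0$ and $\omega(x)=0$, then $x=a(\eta)$ with $\eta\in H^{m,m}(Y_{\mathbb R})$. The same holds on $Y_{\mathbb Q}$. There, $a(\eta)=0$ if and only if $\eta$ lies in the image $\operatorname{Reg}(Y)$ of the Beilinson regulator on $\mathrm{CH}^{m+1}(Y_{\mathbb Q},1)$.

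The $\mathbb Q$-vector spaces $\operatorname{Reg}(Y)$ are preserved by pull-back and by proper push-forward.

**(A4)** The bundle $\bar E$ is log-singular on smooth toroidal compactifications of level at least $3$. Log-singularity is preserved by pull-back.

### Alterations

Over a normal base, a homomorphism between the generic fibres of two semi-abelian schemes extends uniquely [FC, I.2.7]. In particular, semi-abelian extensions are unique.

Start with a semi-abelian scheme over an integral, proper, flat $R$-scheme, with principally polarized abelian generic fibre. By Chow's lemma and de Jong's theorem [dJ, Thm. 8.2], there is a regular projective alteration with normal crossings boundary in the generic fibre. We may require it to dominate a given finite extension of the function field. We may also require it to resolve finitely many rational maps to projective schemes. Include among these the classifying map to a projective model of a toroidal compactification of level $3$. The result is then a family, by (A4).

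Apply this to a finite cover of the Faltings–Chai stack $\overline{\mathcal A}_g$ by a scheme. We get a family $Y$ over $\mathbb Z$, generically finite of some degree $e$ over the stack. As usual, set

$$\widehat{\deg}_{\overline{\mathcal A}_g}\hat P(\bar E)=e^{-1}\,\widehat{\deg}_Y\hat P(\bar E).$$

Any two choices of $Y$ are dominated by a third, so this is well defined. The same definition applies to $\overline{\mathcal M}_g$.

### Siegel varieties

Fix a prime $\ell$ and put $R=\mathbb Z_{(\ell)}$. Let $N=3$ if $\ell=2$, and $N=4$ otherwise. Let $X$ be the moduli scheme over $R[\mu_N]$ of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. We regard $X$ as an $R$-scheme.

The manifold $X(\mathbb C)$ has two conjugate components. Write one of them as $X_{\mathbb C}=\Gamma\backslash\mathbb H_g$, with $\Gamma=\Gamma(N)\subset\mathbf G=\mathrm{Sp}_{2g}(\mathbb R)$. Put $\lambda=c_1(E)$.

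**(S1)** [FC, IV.6.7, V.2.5, V.5.8] There is a toroidal compactification $\bar X$, smooth and projective over $R$, carrying a semi-abelian extension of the universal family. It maps to the minimal compactification $X^*$, which is projective over $R$. A power of $\det E$ descends to an ample bundle on $X^*$. The fibres of $X^*\setminus X$ have dimension $d-g$. Moreover, $\bar X$ is the normalized blow-up of $X^*$ along a subscheme of the boundary. Hence $\lambda-B$ is ample on $\bar X_{\mathbb C}$ for some effective $\mathbb Q$-divisor $B$ supported on the boundary.

**(S2)** [Mu, vdG] Let

$$\mathcal R=\mathbb Q[x_1,\dots,x_g]^{S_g}/(s_2,s_4,\dots,s_{2g}).$$

This is the cohomology ring of the Lagrangian Grassmannian. It has top degree $d$ and satisfies Poincaré duality and hard Lefschetz for $s_1$. The Chern forms of $\bar E$ identify $\mathcal R_{\mathbb R}$ with the algebra of real $\mathbf G$-invariant forms on $\mathbb H_g$. In particular, the forms $\operatorname{ch}_{2k}(\bar E)$ vanish for $k\ge1$. For $Q$ of degree $d$, classical proportionality reads

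$$\int_{\overline{\mathcal A}_g}Q(E)=\gamma_g\langle Q\rangle. \tag{1}$$

Here $\langle\cdot\rangle$ is the functional on $\mathcal R^d$ that takes the value $1$ on $c_1c_2\cdots c_g$. In particular, $\mathcal R$ embeds in $H^*(\bar X_{\mathbb C},\mathbb Q)$.

**(S3)** [EV, Thm. 1.1] For a polarized variation of Hodge structure of weight one with unipotent local monodromy, the Chern character of the Deligne extension vanishes in positive degrees in the rational Chow ring. On $\bar X_{\mathbb C}$ this bundle is an extension of $E^\vee$ by $E$. Rational Chow groups inject under field extension. Therefore $\operatorname{ch}_{2k}(E)=0$ in $\mathrm{CH}^{2k}(\bar X_{\mathbb Q})$ for $k\ge1$.

**(S4)** [COU] Let $\alpha$ run through a sequence in $\mathrm{Sp}_{2g}(\mathbb Q)$ with $\#(\Gamma\backslash\Gamma\alpha\Gamma)\to\infty$. Then the sets $\Gamma\backslash\Gamma\alpha\Gamma$ equidistribute in $\Gamma\backslash\mathbf G$. That is, averages of any compactly supported continuous function converge to its integral for the invariant probability measure $d\gamma$.

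## 3. Hecke operators on the compactification

Let $p\nmid N\ell$ be prime, and note that $p^2\equiv1\pmod N$. Let $X_p$ be the finite étale cover of $X_{\mathbb Q}$ parametrizing pairs $(A,C)$, where $C\subset A[p^2]$ is maximal isotropic and locally isomorphic to $(\mathbb Z/p^2)^g$. There are two maps to $X_{\mathbb Q}$ over $\mathbb Q(\mu_N)$:

$$u(A,C)=A,\qquad v(A,C)=A/C.$$

Over $\mathbb C$, this is the Hecke correspondence of $\alpha_p=\operatorname{diag}(pI_g,p^{-1}I_g)$, with $u(\tau)=\tau$ and $v(\tau)=p^2\tau$. Its degree tends to infinity with $p$.

By §2, some finite extension of the function field of $X_p$ has a regular projective model $W$ over $R$ on which $u$ and $v$ become morphisms to $\bar X$ defining families.

The isogeny $\varphi:A\to A/C$ extends to the semi-abelian schemes over $W$. So does the isogeny $\varphi'$ with $\varphi'\varphi=p^2$. Since $p$ is invertible in $R$, the map $p^{-1}\varphi^*$ is an isomorphism of Hodge bundles. Analytically, $\varphi$ is $z\mapsto p^2z$, and the Gram matrix at $p^2\tau$ is $p^2$ times that at $\tau$. Thus $p^{-1}\varphi^*$ is an isometry:

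$$u^*\bar E\simeq v^*\bar E\quad\text{on }W. \tag{2}$$

Since $\lambda^d\ne0$, the maps $u$ and $v$ have the same degree $e$. Define

$$T_p=e^{-1}u_*v^*,\qquad T_p^t=e^{-1}v_*u^*.$$

These operators act on $\mathrm{CH}^*(\bar X_{\mathbb Q})$ and on the Hodge structure $H^*(\bar X_{\mathbb C},\mathbb Q)$. They are adjoint for the intersection pairing $(\cdot,\cdot)$. By (2), both act as the identity on $\mathcal R$.

Write $H^{j,j}=H^{j,j}(\bar X_{\mathbb C},\mathbb R)$. Define $\Pi:H^{j,j}\to\mathcal R^j_{\mathbb R}$ by

$$(\Pi\phi,\beta)=(\phi,\beta)\quad\text{for all }\beta\in\mathcal R^{d-j}.$$

This is a self-adjoint projection, and it sends rational classes to rational classes.

**Theorem 4.** *If $0<2m<g$, then $T_p\to\Pi$ on $H^{m,m}$ as $p\to\infty$.*

*Proof.* In this proof "positive" means strongly positive. Fix a smooth closed positive form $\psi$ of type $(d-m,d-m)$ on $\bar X_{\mathbb C}$. The classes of such forms span $H^{d-m,d-m}$, because any real form of this type becomes positive after adding a large multiple of a power of a Kähler form.

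*Step 1: a lower bound.* Let $\phi$ be a smooth closed positive $(m,m)$-form on $\bar X_{\mathbb C}$. Lift it to $\mathbb H_g$ and put

$$\operatorname{Av}\phi=\int_{\Gamma\backslash\mathbf G}\gamma^*\phi\;d\gamma .$$

The invariant norm of $\phi$ is bounded by a constant times its trace $\phi\wedge c_1(\bar E)^{d-m}/c_1(\bar E)^d$. This trace is integrable on $X_{\mathbb C}$ for the invariant volume, by (A2). So the integral converges and defines an invariant form.

For every invariant form $\beta$ of complementary degree, Fubini's theorem gives

$$\int_{X_{\mathbb C}}\operatorname{Av}\phi\wedge\beta=\int_{X_{\mathbb C}}\phi\wedge\beta.$$

By (S2) and (A2), $\operatorname{Av}\phi$ is therefore the Chern form representing $\Pi\phi$.

Let $\phi_p$ be the average of $\gamma^*\phi$ over $\gamma\in\Gamma\backslash\Gamma\alpha_p\Gamma$. Discarding sets of measure zero gives

$$(T_p\phi,\psi)=e^{-1}\int_{W_{\mathbb C}}v^*\phi\wedge u^*\psi=\int_{X_{\mathbb C}}\phi_p\wedge\psi .$$

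For fixed $\tau$, the density $(\gamma^*\phi\wedge\psi)_\tau$ is a nonnegative continuous function of $\gamma\in\Gamma\backslash\mathbf G$. Approximate it from below by compactly supported functions and apply (S4). This gives

$$\liminf_p\,(\phi_p\wedge\psi)_\tau\ge(\operatorname{Av}\phi\wedge\psi)_\tau.$$

By Fatou's lemma,

$$\liminf_p\,(T_p\phi,\psi)\ge(\Pi\phi,\psi). \tag{3}$$

*Step 2: no mass escapes to the boundary.* Let $H=\lambda-B$ be the ample class of (S1). Then

$$\lambda^m-H^m=B\sum_{i=0}^{m-1}\lambda^iH^{m-1-i}. \tag{4}$$

The divisor $v^*B$ is effective. The classes $\lambda$ and $H$ are semiample, so they have smooth positive representatives. Hence $\int v^*(\lambda^m-H^m)\,u^*\psi\ge0$. It follows that

$$(T_pH^m,\psi)\le(T_p\lambda^m,\psi)=(\lambda^m,\psi).$$

We claim that $\lambda^m=\Pi H^m$. By hard Lefschetz, every $\beta\in\mathcal R^{d-m}$ is divisible by $\lambda^{d-2m}$. The image of $B$ in $X^*_{\mathbb C}$ has dimension at most $d-g$, which is less than $d-2m$. Since $\lambda$ comes from $X^*_{\mathbb C}$, we get $B\lambda^{d-2m}=0$. By (4), $(H^m,\beta)=(\lambda^m,\beta)$, which proves the claim. Thus, for all $p$,

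$$(T_pH^m,\psi)\le(\Pi H^m,\psi). \tag{5}$$

*Step 3.* Let $\phi\in H^{m,m}$ be arbitrary. For large $c>0$, both classes $cH^m\pm\phi$ have positive representatives. Apply (3) to them and subtract $c$ times (5). We obtain

$$\liminf_p\,\pm(T_p\phi,\psi)\ge\pm(\Pi\phi,\psi)$$

for both signs. Hence $(T_p\phi,\psi)\to(\Pi\phi,\psi)$. ∎

**Corollary 5.** *If $0<2m<g$, there are a prime $p\nmid N\ell$ and a polynomial $\Phi\in\mathbb Q[t]$ with $\Phi(1)=1$ such that*

$$\Phi(T_p)=\Pi\ \text{ on }H^{m,m},\qquad \Phi(T_p^t)=\Pi\ \text{ on }H^{d-m,d-m}.$$

*Proof.* The operator $T_p$ preserves $\ker\Pi\subset H^{m,m}$, because $T_p^t$ fixes $\mathcal R$. By Theorem 4, $T_p-1$ is invertible on $\ker\Pi$ for large $p$.

Take the characteristic polynomial of $T_p$ on $H^{2m}(\bar X_{\mathbb C},\mathbb Q)$. Remove all factors $t-1$, and rescale to obtain $\Phi$ with $\Phi(1)=1$. By Cayley–Hamilton, $\Phi(T_p)$ kills $\ker\Pi$. It fixes $\mathcal R^m_{\mathbb R}$, so it equals $\Pi$. The second identity follows by adjunction. ∎

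## 4. Complete families

The next proposition is a form of the known result for abelian schemes [Kö, MR1, MR3]. We include the computation because we need it at every prime $\ell$, including $2$.

**Proposition 6.** *Let $Z\subset X$ be a closed subscheme that is smooth and projective over $R$. Then $\widehat{\deg}(\delta_k|_Z\cdot x)=0$ in $\mathbb R/\Lambda_\ell$ for every class $x$ on $Z$ of complementary degree.*

*Proof.* Put $m=2k-1$ and let $q$ be the prime dividing $N$. Let $A$ be the universal abelian scheme on $Z$. Let $M=\mathbb Z[\mu_q]$, with an invariant inner product, and consider

$$\pi:A'=A\otimes M\longrightarrow Z.$$

The group scheme $\mu_q$ is constant on $Z$ and acts on $A'$. Its fixed scheme is isomorphic to $A[q]$, which is a disjoint union of $q^{2g}$ sections.

The polarization gives an invariant Kähler fibration structure, flat on the fibres. Scale it so that the cotangent bundle is the pull-back of $\bar\Omega=\bar E\otimes M^\vee$.

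If $e_1,\dots,e_g$ is an orthonormal basis of a fibre of $\bar E$, the algebraic de Rham class of the principal polarization is

$$-\pi\sum_{i,j}(\operatorname{Im}\tau)^{-1}_{ij}\,dz_i\wedge d\bar z_j=-\sum_j e_j\wedge\bar e_j .$$

So the polarization identifies $H^1(A,\mathcal O)$, with the pointwise metric on invariant forms, isometrically with $\bar E^\vee$. Thus the $L^2$ metric on $R^i\pi_*\mathcal O_{A'}$ is that of $\bigwedge^i(\bar E^\vee\otimes M^\vee)$, multiplied by a constant $c$ independent of $i$.

The relative arithmetic Lefschetz formula, proved in [Ta] and written out in [Kö, §3], states here that

$$\sum_i(-1)^i\,\widehat{\operatorname{ch}}_{\mu_q}\big(\overline{R^i\pi_*\mathcal O}\big)-a(\mathcal T)=q^{2g}\;\widehat{\operatorname{ch}}_{\mu_q}(\wedge_{-1}\bar\Omega)^{-1}\,\big(1-a(\rho)\big).$$

In this formula $\mathcal T$ is the equivariant torsion form, $\rho$ is Bismut's equivariant $R$-class of the relative tangent bundle, and cycles have coefficients in $\mathbb Q(\mu_q)$. The form $\mathcal T$ vanishes for a fibrewise isometry of a torus fibration with isolated fixed points [Kö, §2]. Therefore

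$$\big(1-a(\log c)\big)\;\widehat{\operatorname{ch}}_{\mu_q}\Big(\wedge_{-1}\big((\bar E\oplus\bar E^\vee)\otimes M^\vee\big)\Big)=q^{2g}\big(1-a(\rho)\big). \tag{6}$$

The bundle $M^\vee\otimes\mathcal O_Z$ is an orthogonal sum of trivial line bundles with constant metrics, one for each $q$-th root of unity $\xi\ne1$. Twisting by such a line bundle does not change $\widehat{\operatorname{ch}}_{2k}(\bar E\oplus\bar E^\vee)=2\,\widehat{\operatorname{ch}}_{2k}(\bar E)$.

Let $\operatorname{Li}_s(\xi)$ be the analytic continuation of $\sum_{n\geq1}\xi^nn^{-s}$, and put

$$f(s)=\sum_{\xi\ne1}\operatorname{Li}_s(\xi)=(q^{1-s}-1)\zeta(s).$$

We have the expansion

$$\log\frac{1-\xi e^t}{1-\xi}=-\sum_{j\ge1}\operatorname{Li}_{1-j}(\xi)\frac{t^j}{j!}.$$

The $R$-class is additive. On a line bundle with eigenvalue $\xi$ and first Chern class $t$, it equals $r(\xi,t)-r(\bar\xi,-t)$, where

$$r(\xi,t)=\sum_{j\ge0}\Big(\partial_s\operatorname{Li}_s(\xi)\big|_{s=-j}+\tfrac12\mathcal H_j\operatorname{Li}_{-j}(\xi)\Big)\frac{t^j}{j!}.$$

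Each eigenbundle of the tangent bundle is $E^\vee$, and $m$ is odd. So the degree $m$ part of $\rho$ is $-\big(2f'(-m)+\mathcal H_mf(-m)\big)\operatorname{ch}_m(E)$.

Divide (6) by $q^{2g}$, take logarithms, and use $a(\rho)^2=0$. In degree $2k$ we find

$$-2f(-m)\,\widehat{\operatorname{ch}}_{2k}(\bar E)=a\Big(\big(2f'(-m)+\mathcal H_mf(-m)\big)\operatorname{ch}_m(E)\Big).$$

The number $f(-m)$ is rational and nonzero, and

$$\frac{f'(-m)}{f(-m)}-\frac{\zeta'(-m)}{\zeta(-m)}\in\mathbb Q\log q\subset\Lambda_\ell.$$

Multiplying by $x$ and taking degrees gives the assertion modulo $\mathbb Q(\mu_q)\cdot\Lambda_\ell$. Since $q\le3$, taking real parts gives it modulo $\Lambda_\ell$. ∎

**Lemma 7.** *If $0<2m<g$, there is a closed subscheme $Z\subset X$, smooth and projective over $R$ of relative dimension $2m$, whose class in $\mathrm{CH}^*(\bar X_{\mathbb Q})$ is a positive multiple of $\lambda^{d-2m}$.*

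*Proof.* Embed $X^*$ in a projective space over $R$ by a power of $\det E$. Poonen's Bertini theorem [Po, Thm. 1.2] provides hypersurfaces over $\mathbb F_\ell$ that meet a given smooth quasi-projective scheme transversally and avoid finitely many given closed points outside it.

Apply it $d-2m$ times on the closed fibre. At each step, keep the intersection with $X$ smooth of the expected dimension, and avoid a point on each component of the remaining intersection with the boundary. Since $d-2m>d-g$, the final intersection misses the boundary.

Lift the equations to $R$, and let $Z\subset X^*$ be their zero scheme. Along its closed fibre, $Z$ lies in $X$ and is smooth over $R$ of relative dimension $2m$. By properness, the same holds everywhere. So $Z$ is cut out in $\bar X$, in the expected codimension, by $d-2m$ sections of powers of $\det E$. ∎

## 5. Proof of Theorem 3

Put $m=2k-1$ and $\delta=\delta_k$. In Steps 1–4 we work on $\bar X$ over $R=\mathbb Z_{(\ell)}$ and assume $g>2m$.

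**Step 1: pairing with $\delta$ depends only on homology classes.**

We have $\omega(\delta)=0$ by (S2). By (S3), $\operatorname{cyc}(\delta)$ vanishes on the generic fibre. It is therefore the class of a cycle $V$ of codimension $m$ in the smooth closed fibre $\bar X_{\mathbb F_\ell}$. By (A3),

$$\delta=(V,0)+a(\eta),\qquad \eta\in H^{m,m}(\bar X_{\mathbb R}). \tag{7}$$

For $z\in\mathrm{CH}_m(\bar X_{\mathbb Q})$, let $\operatorname{sp}(z)$ be its specialization to the closed fibre. Define the $\mathbb Q$-linear functional

$$L(z)=\deg_{\mathbb F_\ell}\big(V\cdot\operatorname{sp}(z)\big)\log\ell+\frac12\int_{z(\mathbb C)}\eta\ \in\ \mathbb R/\Lambda_\ell .$$

Specialization is compatible with étale cycle classes under smooth proper base change [Fu, §20.3]. So if $z$ is homologically trivial, then $\operatorname{sp}(z)$ is numerically trivial. Hence $L(z)$ depends only on the class of $z$ in $H^{d-m,d-m}$.

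Let $f:Y\to\bar X$ be a morphism defining a family over $R$, and let $x\in\widehat{\mathrm{CH}}{}^{\dim Y-2k}(Y)$. We claim that

$$\widehat{\deg}(f^*\delta\cdot x)=L\big(f_*\operatorname{cyc}(x)|_{\bar X_{\mathbb Q}}\big). \tag{8}$$

By (A1) and (A2), the term $a(\eta)$ of (7) contributes the integral in the definition of $L$. The product $f^*(V,0)\cdot x$ is a zero-cycle on the closed fibre, with no archimedean part. By the projection formula, its degree is the intersection number of $V$ with $f_*\operatorname{cyc}(x)$. Vertical components of the latter cycle contribute zero, because the closed fibre is a smooth principal divisor. The horizontal components give the first term of $L$. This proves (8).

**Step 2: $L$ is Hecke invariant.**

Given $z$, choose $x\in\widehat{\mathrm{CH}}{}^{d-m}(\bar X)$ whose cycle class restricts to $z$. By (2), we have $u^*\delta=v^*\delta$ on $W$. Applying (8) to both $u$ and $v$ gives

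$$e\,L(z)=\widehat{\deg}(u^*\delta\cdot u^*x)=\widehat{\deg}(v^*\delta\cdot u^*x)=e\,L(T_p^tz).$$

**Step 3: $L=0$.**

Take $p$ and $\Phi$ as in Corollary 5. By Steps 1 and 2,

$$L(z)=L\big(\Phi(T_p^t)z\big)=L(\Pi z).$$

The class $\Pi z$ is rational. By hard Lefschetz, it equals $\lambda^{d-2m}Q(E)$ for a rational symmetric polynomial $Q$ of degree $m$.

Let $Z$ be as in Lemma 7. Applying (8) to the components of $Z$ shows that a positive multiple of $L(\Pi z)$ equals $\widehat{\deg}\big(\delta|_Z\cdot\hat Q(\bar E)\big)$. This vanishes by Proposition 6. Thus $L=0$.

**Step 4: $\delta$ vanishes on $\bar X_{\mathbb Q}$.**

Restriction to one component identifies $H^{m,m}(\bar X_{\mathbb R})$ with $H^{m,m}$. On the generic fibre, (7) reads $\delta=a(\eta)$. By (2) and (A3), we have $u^*\eta-v^*\eta\in\operatorname{Reg}(W)$. Pushing forward by $u$ gives $(1-T_p)\eta\in\operatorname{Reg}(\bar X)$.

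The space $\operatorname{Reg}(\bar X)$ is stable under $T_p$, and $1-t$ divides $1-\Phi(t)$ in $\mathbb Q[t]$. Hence

$$\eta-\Pi\eta=\big(1-\Phi(T_p)\big)\eta\in\operatorname{Reg}(\bar X).$$

By Step 3, $(\eta,\beta)\in\Lambda$ for all $\beta\in\mathcal R^{d-m}$. Therefore $\Pi\eta\in\mathcal R^m\otimes_{\mathbb Q}\Lambda$. This space lies in $\operatorname{Reg}(\bar X)$, since it is spanned by regulators of products of a cycle with a nonzero rational number. So $\eta\in\operatorname{Reg}(\bar X)$, and $\delta$ vanishes on $\bar X_{\mathbb Q}$.

**Step 5: arbitrary families.**

Let $(Y,G)$ be a family over $\mathbb Z$, with $G$ of any relative dimension. Fix a prime $\ell$ and an elliptic curve $A_0$ over $R=\mathbb Z_{(\ell)}$.

Replacing $G$ by $G\times A_0^r$ on $Y_R$ adds to $\bar E$ an orthogonal sum of trivial line bundles with constant metrics. This does not change $\delta$. We may therefore assume that the relative dimension $g$ exceeds $2m$.

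By §2, there is an alteration $\pi:Y'\to Y_R$ on which this family is the pull-back of the universal one along a morphism $f:Y'\to\bar X$. Then $\pi^*\delta=f^*\delta$. By (8) and Step 3,

$$\deg(\pi)\,\widehat{\deg}(\delta\cdot x)=\widehat{\deg}(f^*\delta\cdot\pi^*x)=0\quad\text{in }\mathbb R/\Lambda_\ell .$$

So the real number $\widehat{\deg}(\delta\cdot x)$ lies in $\Lambda_\ell$ for every $\ell$. It is therefore zero, which proves (a).

By Step 4, $\pi^*\delta$ vanishes on $Y'_{\mathbb Q}$. Pushing forward its cycle class shows that $\operatorname{cyc}(\delta)$ vanishes on $Y_{\mathbb Q}$. By (A3), $\delta=a(\eta')$ on $Y_{\mathbb Q}$, with $\pi^*\eta'\in\operatorname{Reg}(Y')$. Pushing forward again gives $\eta'\in\operatorname{Reg}(Y)$. This proves (b). ∎

## 6. The Chern numbers

Write $\equiv$ for equality of arithmetic degrees against all classes of complementary degree. Since $\hat s_j(\bar E)=j!\,\widehat{\operatorname{ch}}_j(\bar E)$, Theorem 3(a) says that

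$$\hat s_{2k}(\bar E)\equiv-2k\;a\big(\kappa_k\,s_{2k-1}(E)\big). \tag{9}$$

*Proof of Theorems 1 and 2.* Since $\mathcal R^{d+1}=0$, we can write $P=\sum_{j=1}^gs_{2j}Q_j$, with $Q_j$ symmetric and homogeneous of degree $d+1-2j$. By (9), (A1) and (1),

$$\widehat{\deg}_{\overline{\mathcal A}_g}\hat P(\bar E)=-\gamma_g\sum_{k=1}^gk\,\langle s_{2k-1}Q_k\rangle\,\kappa_k .$$

It remains to show that, for $1\le k\le g$,

$$k\,\langle s_{2k-1}Q_k\rangle=\langle P\,s_{2k-1}s_{-2k}\rangle. \tag{10}$$

Put $y_i=x_i^2$ and $\Delta(x)=\prod_{i<j}(x_j-x_i)$. For a symmetric polynomial $F$, the part of $F\Delta(x)$ that is odd in every variable is alternating. It therefore equals

$$x_1\cdots x_g\,\Delta(y)\,I(F)$$

for a symmetric polynomial $I(F)$ in $y$. (This is the usual push-forward for Lagrangian Grassmann bundles.) The operator $I$ is linear over symmetric polynomials in $y$. If $F$ has degree $d+2r$, then $I(F)$ has degree $r$ in $y$. In particular, $I(F)=0$ for $r<0$, and $I(F)=\langle F\rangle$ for $r=0$.

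For $r=k$, the number $\langle Fs_{-2k}\rangle$ is the coefficient of $y_2y_3^2\cdots y_g^{g-1}$ in $I(F)\,\Delta(y)\sum_iy_i^{-k}$. By the Weyl character formula, this is the Hall inner product of $I(F)$ with $\sum_iy_i^k$. In degree $k\le g$, distinct products of power sums are orthogonal, and $\sum_iy_i^k$ has squared norm $k$.

Now take $F=Ps_{2k-1}$, so that

$$I(F)=\sum_j\Big(\sum_iy_i^j\Big)\,I(Q_js_{2k-1}).$$

The terms with $j>k$ vanish. The terms with $j<k$ are combinations of products of at least two power sums, so they contribute zero. The term $j=k$ contributes $k\langle Q_ks_{2k-1}\rangle$. This proves (10). ∎

The table in §1 is obtained from the classical formula $n!\,\Delta(a_1,\dots,a_g)/\prod_i a_i!$ for the coefficient of $\prod_i x_i^{a_i}$ in $s_1^n\Delta(x)$, where $\sum_i a_i=n+\binom g2$.

We close with two intersection numbers that isolate a single zeta derivative. Write $\lambda_i=c_i(E)$.

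**Corollary 8.** *On every family over $\mathbb Z$ with $G$ of relative dimension $g$, we have $\hat\lambda_g^2\equiv-2a(\kappa_g\lambda_g\lambda_{g-1})$. In particular, for $g\ge2$,*

$$\widehat{\deg}_{\overline{\mathcal A}_g}\big(\hat\lambda_1\cdots\hat\lambda_{g-2}\,\hat\lambda_g^2\big)=-\gamma_g\,\kappa_g,$$

$$\widehat{\deg}_{\overline{\mathcal M}_g}\big(\hat\lambda_{g-2}\,\hat\lambda_g^2\big)=-\frac{|\zeta(3-2g)\,\zeta(1-2g)|}{2\,(2g-2)!}\,\kappa_g .$$

*Proof.* Let $J=(s_2,\dots,s_{2g})$. Newton's identities give

$$(x_1\cdots x_g)^2-\frac{(-1)^{g-1}}{g}\,s_{2g}\in J^2.$$

By (9) and (A1), elements of $J^2$ give numerically trivial arithmetic classes. Applying $\sum_i\partial/\partial x_i$ to the displayed relation gives $\lambda_g\lambda_{g-1}=(-1)^{g-1}s_{2g-1}$ in $\mathcal R$. The first assertion now follows from (9).

The formula on $\overline{\mathcal A}_g$ follows from (1). The formula on $\overline{\mathcal M}_g$ follows by applying the first assertion to the generalized Jacobian and using the Hodge integral [FP]

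$$\int_{\overline{\mathcal M}_g}\lambda_{g-2}\lambda_{g-1}\lambda_g=\frac{|\zeta(3-2g)\,\zeta(1-2g)|}{2\,(2g-2)!}.\qquad\blacksquare$$
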